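# Weak inverse mean curvature flow is eventually smooth on asymptotically hyperbolic manifolds of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every proper weak inverse mean curvature flow on a conformally compact manifold is smooth after a finite time. There is no restriction on the dimension, the topology, the conformal infinity or the interior curvature. The same holds on manifolds asymptotic, at any rate, to a rank one symmetric space of noncompact type. In $\mathbb H^n$ we obtain explicit waiting times for all $n\ge3$. We deduce sharp Minkowski inequalities in hyperbolic and AdS–Schwarzschild space, in all dimensions and without star-shapedness.

## 1. Introduction

Throughout, $n\ge3$, $(M^n,g)$ is smooth, complete, connected and noncompact, and $\Omega\ne\emptyset$ is a bounded open set with smooth boundary. The *weak inverse mean curvature flow* (IMCF) from $\Omega$ is the proper locally Lipschitz function $u\ge0$ that vanishes on $\Omega$ and solves
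$$\operatorname{div}\frac{\nabla u}{|\nabla u|}=|\nabla u|\quad\text{in } M\setminus\overline\Omega \tag{1}$$
in the sense of Huisken–Ilmanen [HI1]. Put $E_t=\{u<t\}$ and $\Sigma_t=\partial E_t$. We write $\nu$, $A$, $H$ for the outward normal, second fundamental form and mean curvature. A compact boundary $\partial M\subset\Omega$ is allowed, since one can double $M$ and smooth the metric inside $\Omega$.

### Previous results

Huisken and Ilmanen [HI2] proved that the weak flow in $\mathbb R^n$ is eventually smooth. For hyperbolic ends, the best results I know are the following.

- Harvie [H] proved that in $\mathbb H^n$, if $B_{r_-}\subset\Omega\subset B_{r_+}$ are concentric, then $\Sigma_t$ is star-shaped for $t>(n-1)\log(\sinh r_+/\sinh r_-)$, and smooth if $3\le n\le7$. His proof uses the reflections of $\mathbb H^n$; see also [BEM].
- Shi and Zhu [SZ] proved eventual smoothness in asymptotically hyperbolic $3$-manifolds with spherical infinity, using the Hawking mass.
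- Harvie and Wang [HW] extended this to asymptotically locally hyperbolic $3$-manifolds, under decay and topological hypotheses. They identify this step as the obstacle to higher-dimensional versions of their results.

Flows from star-shaped data are treated in [G, LW, Z] for warped products and in [KS, P] for other rank one spaces.

### New results

A *model* is a manifold $G=\mathbb R\times N$ with metric $\kappa^{-2}db^2+h_b$. Here $\kappa>0$, $N$ is a simply connected nilpotent Lie group, and $h_b$ is a smooth family of left-invariant metrics with
$$d\mathrm{vol}_{h_b}=e^b\,d\mathrm{vol}_{h_0},\qquad h_b\to0\ \text{ as } b\to-\infty .$$
The first condition says that $b$ solves (1).

**Definition.** $(M,g)$ is *asymptotically horospherical* if there is a smooth function $\rho$, tending to $+\infty$ at infinity, with the following property. Every sequence $p_i\to\infty$ has a subsequence for which there are a model $G$ and embeddings $\iota_i$ into $M$ of open sets exhausting $G$, such that
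$$\iota_i(0,e)=p_i,\qquad \iota_i^*g\to g_G\ \text{in } C^2_{\rm loc},\qquad \rho\circ\iota_i-\rho(p_i)\to b\ \text{in } C^3_{\rm loc}.$$
No rate is required, and $G$ may depend on the subsequence. We put $Z=\nabla\rho/|\nabla\rho|$.

**Example 1: all conformally compact manifolds.** Suppose $x^2g$ extends to a $C^2$ metric on a compactification with smooth boundary defining function $x$. Take $\rho=-(n-1)\log x$. If $p_i=(x_i,y_i)$ tends to a boundary point, choose the coordinates so that $\partial_x\perp\partial_y$ there, and set $\iota_i(b,Y)=(x_ie^{-b/(n-1)},\,y_i+x_iY)$. The limit is $\kappa^{-2}db^2+e^{2b/(n-1)}h$ with $h$ flat.

**Example 2: rank one spaces.** In real, complex, quaternionic or octonionic hyperbolic space, take $\rho=\kappa\,d(o,\cdot)$ away from $o$, where $\kappa$ is the mean curvature of horospheres. Distance functions converge smoothly to a Busemann function, and horospherical coordinates exhibit the space as a model. The same $\rho$ works for any metric whose difference from the symmetric one tends to zero in $C^2$ at infinity.

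**Theorem A.** *Let $(M,g)$ be asymptotically horospherical. For every $\Omega$ the weak flow exists, and there is $T$ such that $u$ is smooth with $\nabla u\ne0$ on $\{u>T\}$. For $t>T$ the $\Sigma_t$ are graphs over a level set of $\rho$ and form a classical IMCF. Moreover,*
$$\sup_{\Sigma_t}\big(|\nabla u-\nabla\rho|+|\nabla^{\Sigma_t}(\nu-Z)|\big)\to0\qquad(t\to\infty).$$

In particular, on a conformally compact manifold with curvature tending to $-1$, all principal curvatures of $\Sigma_t$ tend to $1$. Convergence to a round sphere after rescaling fails already in $\mathbb H^3$ [HuW].

The time $T$ in Theorem A is not explicit, but in $\mathbb H^n$ it can be made so. Let $\Omega^+=\{u=0\}$ be the strictly minimizing hull of $\Omega$, and let $P_0$ be its perimeter.

**Theorem B.** *Let $B_{r_-}(o)\subset\Omega\subset B_{r_+}(o)\subset\mathbb H^n$ with $r_-\ge0$. For every $n\ge3$, the $\Sigma_t$ form a smooth star-shaped IMCF for*
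$$t>\min\Big\{(n-1)\log\frac{\sinh r_+}{\sinh r_-},\ \log\frac{|\partial B_{3r_+}|}{P_0}\Big\}.$$

This removes the restriction $n\le7$ from the main theorem of [H], and adds a bound independent of the inradius.

For $m\ge0$ let $M_m=[s_0,\infty)\times S^{n-1}$ carry the metric
$$g=f^{-2}ds^2+s^2g_{S^{n-1}},\qquad f^2=1+s^2-2ms^{2-n}.$$
For $m>0$, $s_0$ is the zero of $f$ and $M_m$ is AdS–Schwarzschild space. For $m=0$, $s_0=0$ and $M_0=\mathbb H^n$. Put $\omega=|S^{n-1}|$, $H_+=\max(H,0)$ and $V(E)=n\int_Ef+\omega s_0^n$.

**Theorem C.** *Let $\Omega\subset M_m$ be as above, containing the horizon $\{s=s_0\}$ if $m>0$. Let $\Sigma=\overline\Omega\setminus\Omega$, and define $s_+$ by $P_0=\omega s_+^{n-1}$. For every $n\ge3$,*
$$\frac1{(n-1)\omega}\int_\Sigma fH_++2m\ \ge\ s_+^{n-2}+\max\Big\{\frac{V(\Omega^+)}{\omega},\ s_+^n\Big\}. \tag{2}$$
*If $\Sigma$ is connected, equality holds if and only if $\Sigma$ is a coordinate sphere.*

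For outward minimizing $\Omega$ one has $H\ge0$ and $P_0=|\Sigma|$. Inequalities of this form were known for star-shaped mean convex $\Sigma$ [BHW, dLG, GWWX], and for $m=0$, $n\le7$ [H]. For $n=3$, [HW] treats outward minimizing surfaces in more general static spaces.

The proof of Theorem A uses neither reflections nor a monotone quantity. Limits of $u$ at infinity are entire weak solutions on a model, and a Liouville theorem shows that they equal $b$. This replaces the blow-down lemma of [HI1], which has no hyperbolic analogue. A smoothing result for nearly flat level sets then finishes the proof.

## 2. Background

A locally Lipschitz $u$ is a weak solution of (1) on an open set $U$ if
$$\int|\nabla u|-|\nabla w|+(u-w)|\nabla u|\le0$$
for every locally Lipschitz $w$ with $\{w\ne u\}\Subset U$. It is a subsolution (supersolution) if this holds for $w\le u$ ($w\ge u$). A smooth function without critical points that satisfies (1) with $\ge$ ($\le$) is a subsolution (supersolution). We use the following standard facts.

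**(W1) Comparison** [HI1, §§1–2]. If $w$ is a solution or subsolution, so is $\min(w,t)$. Let $w$ be a subsolution and $u$ a supersolution on $U$, both continuous on $\overline U$, with $w\le u$ on $\partial U$. If $U$ is bounded, or $u\to\infty$ at infinity, then $w\le u$. (The bounded case is also the proof of Lemma 3.1 below with $\chi\equiv1$. The other case follows by truncating $w$.)

**(W2) Compactness** [HI1, Theorem 2.1]. Let $u_i$ be weak solutions for metrics $g_i$, with locally uniformly bounded gradients. If $g_i\to g$ and $u_i\to u$ locally uniformly, then $|\nabla u_i|\rightharpoonup|\nabla u|$ and $u$ is a weak solution. (Test with $(1-\chi)u_i+\chi u$ for a cutoff $\chi$, use lower semicontinuity, and then test with $(1-\chi)u_i+\chi w$.)

**(W3) The flow from $\Omega$** [HI1, §1 and Theorem 3.1]. It exists if there is a proper subsolution outside a compact set. Its gradient is bounded in terms of $\sup_{\partial\Omega}H_+$ and the local $C^2$ geometry of $g$. For $t>0$, $E_t$ minimizes $P(F)-\int_F|\nabla u|$ among bounded $F\supset\Omega$. Consequently:

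- $E_t$ is outward minimizing and $P(E_t)=e^tP_0$, and $P_0$ is the least perimeter of a bounded set containing $\Omega$.
- Where $|\nabla u|\le\Lambda$, $E_t$ is a $\Lambda$-minimizer of perimeter with weak mean curvature $0\le H\le\Lambda$.
- For a.e. $t$, $H=|\nabla u|>0$ a.e. on $\Sigma_t$.

Density estimates for $E_s$, $s\uparrow t$, show that $\Sigma_t$ is the support of the perimeter measure.

**(W4) Regularity of $\Lambda$-minimizers** [Ma, Part III], [DS]. The following hold in every dimension. Suppose $\Lambda$-minimizers, for metrics converging in $C^2_{\rm loc}$, converge in $L^1_{\rm loc}$ to a set with smooth boundary. Then their boundaries are locally eventually $C^{1,\alpha}$ and converge in $C^1$. Also, the boundary of a $\Lambda$-minimizer is $C^{1,\alpha}$ near any point where it is touched by an interior ball.

**(W5)** A Lipschitz graph with bounded weak mean curvature is $W^{2,p}_{\rm loc}$ for all $p<\infty$. Indeed, the equation is uniformly elliptic, so the solution is $C^{1,\alpha}\cap W^{2,2}$ [LU, Chapter 4], and $L^p$ theory applies.

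## 3. A Liouville theorem

The first lemma is a weighted version of the comparison argument of [HI1, Theorem 2.2]. It allows noncompact level sets.

**Lemma 3.1.** *Let $u,\tilde u$ be Lipschitz weak solutions on a model $G$, with $u-b$ and $\tilde u-b$ bounded. If $\tilde u\le u$ on $\{b=\beta\}$, then $\tilde u\le u$ on $\{b\ge\beta\}$.*

*Proof.* We work on $\{b\ge\beta\}$. Adding a constant to both functions, assume $\tilde u\ge0$ there. Fix $\lambda\in(0,1)$ and put $w=\lambda\tilde u-u$. It suffices to show $w\le0$. This holds on $\{b=\beta\}$, and on $\{b\ge\beta'\}$ for some $\beta'$. Suppose $\mu=\sup w>0$.

For $\eta\in(0,1)$ let $\chi(b,y)=\exp(-\eta\,d_{h_0}(e,y))$. Constants below are independent of $\eta$. On the slab $\{\beta\le b\le\beta'\}$ we have $|\nabla\chi|\le C\eta\chi$. Nilpotent groups have polynomial volume growth, so the integral of $\chi$ over the slab is at most $C\eta^{-Q}$ for some $Q$. For $0<s<\mu$ set
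$$I_1(s)=\int_{w>s}\chi|\nabla u|,\qquad I_2(s)=\lambda\int_{w>s}\chi|\nabla\tilde u|,$$
$$J_k(s)=\int_s^\mu I_k,\qquad R(s)=\int(w-s)_+|\nabla\chi| .$$
Test $u$ with $u+\chi(w-s)_+$, and test $\tilde u$ with $\tilde u-\lambda^{-1}\chi(w-s)_+$. This is justified by first using $(\chi-1/j)_+$ in place of $\chi$. Convexity of the norm gives
$$I_1-I_2\le J_1+R,\qquad I_2-I_1+\lambda^{-1}J_2\le R .$$
Adding these gives $J_2\le\lambda J_1+2R$. Integrating the first over $(s,\mu)$ gives $J_1-J_2\le(\mu-s)(J_1+R)$. Fix $s_1\in(0,\mu)$ with $\mu-s_1\le(1-\lambda)/2$. Then $J:=J_1+J_2\le CR$ on $[s_1,\mu)$.

The function $\chi$ is independent of $b$, and $(w-s)_+$ vanishes at $b=\beta$. The Poincaré inequality on the $b$-segments of the slab therefore gives
$$R\le C\eta\int\chi(w-s)_+\le C\eta(I_1+I_2)=-C\eta J'\quad\text{a.e.}$$
Hence $J(s)\le C\eta^{-Q}e^{-(s-s_1)/(C\eta)}$ for $s_1<s<\mu$. As $\eta\downarrow0$, the left side is nondecreasing and the right side tends to $0$. So $\nabla w=0$ a.e. on $\{w>s\}$. Then $(w-s)_+$ is constant, hence zero, contradicting $s<\mu$. ∎

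**Theorem 3.2.** *A Lipschitz weak solution $u$ on a model with $u-b$ bounded equals $b$ plus a constant.*

*Proof.* Let $\{e\}=N_0\subset N_1\subset\dots\subset N_k=N$ be the upper central series. Assume inductively that $u$ is invariant under left translation by $N_j$, and let $z\in N_{j+1}$. The function $\tilde u(b,y)=u(b,zy)$ is a weak solution, since left translation is an isometry. As $zyz^{-1}y^{-1}\in N_j$, we have $\tilde u(b,y)=u(b,yz)$. Therefore
$$|\tilde u(\beta,y)-u(\beta,y)|\le \operatorname{Lip}(u)\,d_{h_\beta}(z,e)\quad\text{for all }y .$$
By Lemma 3.1 the same bound holds on all of $\{b\ge\beta\}$. Letting $\beta\to-\infty$ gives $\tilde u=u$.

Thus $u$ depends only on $b$. Lemma 3.1, applied in both directions to $u$ and $b-\beta+u(\beta)$, finishes the proof. ∎

## 4. Limits of the flow at infinity

Let $M$ be asymptotically horospherical. Arguing by contradiction from the definition, we find $K$ and $R_0$ with $\overline\Omega\subset\{\rho<R_0\}$ such that on $\{\rho\ge R_0\}$:

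- $K^{-1}\le|\nabla\rho|\le K$ and $|\mathrm{Rm}|+|\nabla^2\rho|+|\nabla^3\rho|\le K$;
- each point is the centre of a chart of radius $1/K$ in which $K^{-1}\le g\le K$ and $\|g\|_{C^2}\le K$.

In the same way, $\operatorname{div}Z/|\nabla\rho|\to1$ at infinity. So $\rho/2$ is a subsolution outside a compact set. By (W3), $u$ exists and $|\nabla u|\le\Lambda$ on $M$ for some $\Lambda$.

The flow $\Phi_s$ of $\nabla\rho/|\nabla\rho|^2$ identifies $\{\rho\ge R_0\}$ with $[R_0,\infty)\times S$, where $S=\{\rho=R_0\}$ is compact. Graphs over $S$ refer to this identification. Under $\iota_i$, $\Phi_s$ converges in $C^1_{\rm loc}$ to the map $(b,y)\mapsto(b+s,y)$.

After increasing $R_0$, there are $c,C>0$ with
$$\big\|d\Phi_{-s}|_{\ker d\rho}\big\|\le Ce^{-cs}\quad\text{at points where }\rho\ge R_0+s,\ s\ge0. \tag{3}$$
Indeed, there is $L$ such that at every point far enough out, this norm is at most $1/2$ for some $s\in[1,L]$. Otherwise a limit model would violate $h_b\to0$. The norm is uniformly bounded for $s\le L$, so iteration gives (3).

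**Lemma 4.1.** *There is $C_0$ such that for each $\epsilon\in(0,\frac14)$ and all $p$ outside a compact set depending on $\epsilon$,*
$$|u(\Phi_sp)-u(p)-s|\le C_0+\epsilon s\qquad\text{for all }s\ge0 .$$

*Proof.* Let $R=\rho(p)$ be so large that $|\operatorname{div}Z/|\nabla\rho|-1|\le\epsilon$ on $\{\rho\ge R\}$. On this set write $s=\rho-R$. Constants below are independent of $R$ and $\epsilon$.

Let $\psi$ be the extension of $u|_{\{s=0\}}$ that is constant along flow lines. By (3), $|\nabla\psi|\le Ce^{-cs}$. Take a partition of unity $\{\chi_j\}$ at a fixed scale, with bounded overlap and uniform $C^2$ bounds. Put $\tilde\psi=\sum\psi(q_j)\chi_j$ with $q_j\in\operatorname{supp}\chi_j$. For $s\ge C$,
$$|\tilde\psi-\psi|+|\nabla\tilde\psi|+|\nabla^2\tilde\psi|\le Ce^{-cs}.$$

Let $w_\pm=\tilde\psi+F_\pm(s)$, where $F_\pm(0)=0$ and $F_\pm'=1\pm(\epsilon+Be^{-cs})$. Consider $s\ge s_1$, with $s_1$ large and $Be^{-cs_1}\le\frac14$. There $\frac12\le F'_\pm\le\frac32$ and $|F_\pm''|\le c$. The normal to the level sets of $w_\pm$ is parallel to $\nabla\rho+\nabla\tilde\psi/F'_\pm$. So, with constants independent of $B$,
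$$\operatorname{div}\frac{\nabla w_\pm}{|\nabla w_\pm|}=\operatorname{div}Z+O(e^{-cs}),\qquad|\nabla w_\pm|=F_\pm'|\nabla\rho|+O(e^{-cs}).$$
Fix $B$ large, and then $s_1$. On $\{s>s_1\}$, $w_+$ is a proper supersolution and $w_-$ is a subsolution. On $\{s=s_1\}$ we have $|u-w_\pm|\le C$, because $u$ is Lipschitz. By (W1), $w_--C\le u\le w_++C$ on $\{s\ge s_1\}$. This gives the claim for $s\ge s_1$, and the Lipschitz bound gives it for $s\le s_1$. ∎

**Proposition 4.2.** *For $p_i,\iota_i$ as in the Definition, $u\circ\iota_i-u(p_i)\to b$ locally uniformly. For all large $t$, $E_t$ is the region below a $C^1$ graph over $S$, and $\sup_{\Sigma_t}|\nu-Z|\to0$.*

*Proof.* By (W2), every subsequential limit $u_\infty$ is a Lipschitz weak solution on $G$ with $u_\infty(0,e)=0$. By Lemma 4.1,
$$|u_\infty(b,y)-u_\infty(\beta,y)-(b-\beta)|\le C_0\qquad(\beta\le b).$$
Combine this with the same inequality at $(b,y)=(0,e)$, and let $\beta\to-\infty$. Since $d_{h_\beta}(y,e)\to0$, we get $|u_\infty-b|\le2C_0$. By Theorem 3.2, $u_\infty=b$.

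If $p_i\in\Sigma_{t_i}$ and $t_i\to\infty$, then $\iota_i^{-1}(E_{t_i})\to\{b<0\}$ in $L^1_{\rm loc}$ along a subsequence. By (W4), the boundaries converge in $C^1$. So $\Sigma_t$ is $C^1$ for large $t$, and $|\nu-Z|\to0$ uniformly. Each flow line starting on $S$ then crosses $\Sigma_t$ only outwards, hence exactly once. ∎

## 5. Smoothing

For a graph $\varphi(y,t)$, the mean curvature and the IMCF equation have the form
$$H[\varphi]=\gamma-a^{ij}D_{ij}\varphi,\qquad \varphi_t=\beta/H[\varphi],$$
where $\beta>0$, $\gamma$ and $(a^{ij})>0$ depend on $(y,\varphi,D\varphi)$.

**Lemma 5.1.** *A smooth graphical IMCF with $|D\varphi|$, $H$ and $1/H$ bounded satisfies interior parabolic $C^{2,\alpha}$ estimates. These depend only on those bounds and on ellipticity and $C^2$ bounds for $g$. Higher derivatives are bounded in terms of higher norms of $g$.*

*Proof.* At each time $\varphi$ solves a uniformly elliptic quasilinear equation in divergence form with bounded right side. So $D\varphi$ is Hölder in $y$ [GT, Theorem 13.1]. Since $\varphi_t$ is bounded, interpolation makes $D\varphi$ Hölder in $t$ as well. Thus $\beta,\gamma,a^{ij}$ are Hölder functions of $(y,t)$.

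Extend $H\mapsto1/H$ by its tangent lines outside the given range of $H$. The equation becomes uniformly parabolic and convex in $D^2\varphi$, with Hölder coefficients. The Evans–Krylov theorem and its Hölder-coefficient version [Wa] give the $C^{2,\alpha}$ estimate. Schauder theory gives the rest. ∎

**Lemma 5.2.** *Let $\varphi$ be a Lipschitz graph over a closed manifold with $0\le H[\varphi]\le\Lambda$ weakly. There are smooth $\varphi_k\to\varphi$ in $C^1$ with $-o(1)\le H[\varphi_k]\le\Lambda+o(1)$ uniformly.*

*Proof.* Fix $p>2(n-1)$. By (W5), $\varphi\in W^{2,p}\subset C^{1,1/2}$. Let $\varphi_k=\sum\chi_j\varphi_{j,k}$, where $\{\chi_j\}$ is a partition of unity and $\varphi_{j,k}$ is the mollification of $\varphi$ at scale $1/k$ in the $j$-th chart.

On a ball of radius $1/k$, the $1$-jets of all these functions differ by $O(k^{-1/2})$, and the average of $|D^2\varphi|$ is $O(k^{(n-1)/p})$. Since $\sum\chi_j=1$, the terms containing derivatives of $\chi_j$ sum to $O(k^{-1/2})$. Hence $H[\varphi_k]$ differs by $O(k^{-1/2+(n-1)/p})$ from a convex combination of mollifications of $H[\varphi]$. ∎

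The next result holds in any manifold in which a region is identified with (interval)$\,\times\,S$, $S$ closed, by the flow of $\nabla\rho/|\nabla\rho|^2$. Estimating $1/H$ together with an angle function is an idea from [HI2]. The version here needs no conformal Killing field.

**Proposition 5.3.** *Given $K$, there are $\delta,\tau,\sigma,C>0$, depending only on $n$ and $K$, with the following property. Let $t_0>0$ and $\varphi_0\in C^1(S)$. Suppose that on the collar $\mathcal N=\{|\rho-\varphi_0|\le1/K\}$ we have $E_{t_0}=\{\rho<\varphi_0\}$ and*
$$K^{-1}\le|\nabla\rho|\le K,\qquad\operatorname{div}Z\ge K^{-1},\qquad|\mathrm{Rm}|+|\nabla Z|+|\nabla^2Z|+|\nabla u|\le K .$$
*Suppose also that $|\nu-Z|\le\delta/4$ on the graph of $\varphi_0$, and that for some $t_1\in(t_0,t_0+\tau]$,*
$$E_{t_1}\subset E_{t_0}\cup\{\varphi_0\le\rho<\varphi_0+\sigma\}.$$
*Then $u$ is smooth on $\{t_0<u<t_1\}$, and its level sets there are graphs with $C^{-1}(t-t_0)^{1/2}\le H\le C$.*

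*Proof.* **Step 1: a priori estimates.** In this step we allow any metric satisfying the geometric bounds with $2K$ in place of $K$. Consider a smooth closed graphical IMCF in $\mathcal N$, and put
$$\xi=\nu-Z,\quad q=\tfrac12|\xi|^2,\quad \Theta=|\nabla^\Sigma\xi|^2,\quad v=1/H,\quad\mathcal L=\partial_t-v^2\Delta .$$
Assume $0<H\le2K$ and $|\xi|\le\delta/2$ at $t=0$. We work on a time interval, of length at most $1$, on which $|\xi|\le\delta$. The standard equation
$$\mathcal Lv=(|A|^2+\mathrm{Ric}(\nu,\nu))v^3 \tag{4}$$
gives $\frac d{dt}\max H^2\le C$. Hence $H\le C$.

Apply $\mathcal L$ to vector fields using the ambient connection. We have $\partial_t\nu=v^2\nabla H$. The Codazzi equation gives $\Delta\nu=\nabla H-|A|^2\nu+O(1)$. Also $\mathcal LZ=v^2(2H\nabla_\nu Z-\operatorname{tr}_\Sigma\nabla^2Z)$. Thus $\mathcal L\xi=v^2(|A|^2\nu+O(1))$. Since $\langle\xi,\nu\rangle=q$ and $|A|^2\le2\Theta+C$, we get for $\delta\le\frac12$
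$$\mathcal Lq\le v^2(q|A|^2-\Theta+C\delta)\le v^2(C\delta-\Theta/2).$$

Since $|Z|=1$, we also have
$$H=\operatorname{div}_\Sigma\xi+\operatorname{div}Z-\langle\nabla_\nu Z,\xi\rangle .$$
Call a point *slow* if $H\le1/(4K)$ there. For all small $\delta$, the last identity gives $\Theta\ge c_0>0$ at slow points, with $c_0$ independent of $\delta$. So at slow points
$$\mathcal Lq\le-v^2\Theta/4,\qquad|A|^2+\mathrm{Ric}(\nu,\nu)\le C_1\Theta, \tag{5}$$
with $C_1$ independent of $\delta$. At all other points $\mathcal Lq\le C$.

Put $\mu=4(C_1+2)$ and fix $\delta\le1/\mu$ small enough for (5). The maximum principle gives $q\le\delta^2/8+Ct$. So $|\xi|<\delta$ persists up to a time $\tau=\tau(n,K)$.

Now let $Q=\log v+\mu q$. At a spatial maximum of $Q$,
$$|\nabla\log v|^2=\mu^2|\nabla q|^2\le\mu^2\delta^2\Theta\le\Theta .$$
Since $0\le\mu q\le1$, the maximum point is slow whenever $\max Q\ge1+\log(4K)$. In that case (4) and (5) give
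$$\mathcal LQ\le v^2\Theta\,(C_1+1-\mu/4)\le-c_0v^2\le-c_0e^{2Q-2}.$$
ODE comparison yields $v\le Ct^{-1/2}$, independently of the initial lower bound for $H$.

The graph function satisfies $\varphi_t=v|\nabla\rho|/\langle\nu,Z\rangle$, so
$$c\le\varphi_t\le Ct^{-1/2}. \tag{6}$$
After shrinking $\tau$, a flow starting within $1/(2K)$ of $\varphi_0$ stays inside $\mathcal N$. By short-time existence and Lemma 5.1, it exists on $[0,\tau]$. Set $\sigma=c\tau$.

**Step 2: a smooth flow from $\varphi_0$.** By (W3), Lemma 5.2 applies to $\varphi_0$ and gives graphs $\varphi_k$. In the metric $g_k=e^{2\epsilon_k\rho}g$, the graph of $\varphi_k$ has mean curvature
$$e^{-\epsilon_k\rho}\big(H[\varphi_k]+(n-1)\epsilon_k\partial_\nu\rho\big).$$
This is positive if $\epsilon_k\downarrow0$ slowly enough. Since $g_k\to g$ smoothly on $\mathcal N$, Step 1 applies to $g_k$ and $\varphi_k$ for large $k$. By Lemma 5.1 and (6), a subsequence of these flows converges to an IMCF $\varphi$ for $g$. It is smooth for $0<t\le\tau$, obeys the same estimates, and attains $\varphi_0$ continuously.

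**Step 3: identification.** On $U=\{\varphi_0<\rho<\varphi(\cdot,\tau)\}$ define $\tilde u=t_0+t$ on the graph of $\varphi(\cdot,t)$. This is a smooth solution of (1). The outer boundary of $U$ lies in $\{\rho\ge\varphi_0+\sigma\}$, where $u\ge t_1$. Thus $\min(u,t_1)$ and $\min(\tilde u,t_1)$ agree on $\partial U$, and by (W1) they agree on $U$. Finally, $\{t_0<u<t_1\}\subset U$. ∎

**Proof of Theorem A.** For large $t_0$, Section 4 provides all the hypotheses of Proposition 5.3 except the last, with a fixed $K$. Put $t_1=t_0+\min(\tau,\sigma/2)$. By Proposition 4.2, $u(\Phi_\sigma p)-u(p)\to\sigma$ as $p\to\infty$. So for large $t_0$ we have $u>t_1$ on the graph of $\varphi_0+\sigma$. Since $E_{t_1}$ is the region below a graph, the last hypothesis holds too.

As $t_0$ is arbitrary, the flow is smooth for all large $t$, with $C^{-1}\le H\le C$.

Finally let $p_i\in\Sigma_{t_i}$ with $t_i\to\infty$, and pass to a model. Near $(0,e)$, the hypersurfaces $\iota_i^{-1}(\Sigma_{t_i+t})$, $|t|<1$, are graphs $b=\varphi_i(y,t)$ with bounded gradient, and $\varphi_i\to t$ uniformly. By Lemma 5.1 their first and second spatial derivatives converge as well. So the normals and second fundamental forms converge to those of $\{b=0\}$, and $|\nabla u|(p_i)=H(p_i)\to\kappa=|\nabla b|$. This proves the stated limit. ∎

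## 6. Proof of Theorem B

Write $B=\overline{B_{r_+}(o)}$, $r=d(o,\cdot)$ and $T_*=\max_Bu$. We use the reflection principle of Chow–Gulliver [CG] and Harvie [H]:
$$d(z,y)\le d(z,x)\ \text{ for all }z\in\Omega\quad\Longrightarrow\quad u(y)\le u(x). \tag{7}$$
To see this, let $\mathcal R$ be the reflection exchanging $x\neq y$, and $\Pi$ the open half-space containing $x$ bounded by its mirror. Then $\Pi\cap\overline\Omega=\emptyset$, and (W1) on $\Pi\setminus\mathcal R(\overline\Omega)$ gives $u\circ\mathcal R\le u$ on $\Pi$.

**Bounds for $T_*$.** Comparison with expanding spheres gives $T_*\le(n-1)\log(\sinh r_+/\sinh r_-)$. Next suppose $e^tP_0>|\partial B_{3r_+}|$. Since $E_t$ is outward minimizing, it contains a point $x$ with $r(x)>3r_+$. By (7), $u\le u(x)<t$ on $B$. This gives the second bound.

**Smoothness after $T_*$.** Let $t_0>T_*$. Outside $B$, the field $\partial_r$ makes an acute angle with $\nabla d(z,\cdot)$ for every $z\in B$. By (7) and compactness, $u$ is locally nondecreasing in an open cone of directions around $\partial_r$. Hence $\Sigma_{t_0}$ is a Lipschitz radial graph, and Lemma 5.2 applies to it.

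In the Poincaré ball centred at $o$, $H=\frac12(1-|x|^2)H_{\rm Euc}+(n-1)x\cdot\nu_{\rm Euc}$. A Euclidean dilation by $\lambda>1$ close to $1$ therefore changes $H$ to
$$\theta H+(n-1)(\lambda-\theta)\,x\cdot\nu_{\rm Euc},\qquad\theta=\frac{1-\lambda^2|x|^2}{\lambda(1-|x|^2)}\in(0,1).$$
Dilate the graphs of Lemma 5.2 by factors $\lambda_k\downarrow1$ chosen to converge slowly. We obtain smooth star-shaped hypersurfaces with $0<H\le C$ that converge to $\Sigma_{t_0}$ in $C^1$. By [G], their flows exist smoothly for all time and remain star-shaped.

We estimate these flows as in [HI2, LW]. The function $w=\sinh r\,\langle\partial_r,\nu\rangle$ satisfies $\mathcal Lw=v^2|A|^2w$, so $w\ge w_0>0$ uniformly in $k$. At a maximum of $v/w$, (4) gives
$$\partial_t\log(v/w)\le-(n-1)v^2\le-(n-1)w_0^2(v/w)^2 .$$
Hence $v\le Cw\,t^{-1/2}$. On bounded time intervals, $H$ is bounded by (4) and $r$ is bounded by comparison with spheres.

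By Lemma 5.1, the flows subconverge to a smooth star-shaped flow for $t>0$ that attains $\Sigma_{t_0}$ continuously. It encloses expanding spheres, so it foliates the exterior of $\Sigma_{t_0}$. By (W1), its arrival time is $u-t_0$. ∎

## 7. Proof of Theorem C

We follow the strategy of [BHW, FS, We, H]. Since the level sets may be singular, we prove the two monotonicity statements in full. We use the identities
$$\nabla^2f=f(\mathrm{Ric}+ng),\qquad\Delta f=nf,\qquad\nabla X=f\,\mathrm{Id}\ \text{ for }X=sf\partial_s .$$
The divergence theorem gives $\int_{\Sigma_t}\partial_\nu f=V(E_t)+(n-2)m\omega$. Put
$$a=\frac{n-2}{n-1},\qquad\mathcal V(t)=e^{-\frac{nt}{n-1}}\frac{V(E_t)}\omega,\qquad\mathcal I(t)=\frac1{(n-1)\omega}\int_{\Sigma_t}fH+2m,$$
and let $\mathcal I_0$ be the left side of (2).

**Lemma 7.1.** *$\mathcal V$ is nondecreasing on $(0,\infty)$.*

*Proof.* By the coarea formula and (W3),
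$$V(E_{t_2})-V(E_{t_1})\ge n\int_{t_1}^{t_2}\int_{\Sigma_t}\frac fH\,dt .$$
So it suffices to prove $(n-1)\int_{\Sigma_t}f/H\ge V(E_t)$ when $H>0$ a.e. on $\Sigma_t$. We adapt Brendle's proof [B] of this inequality for smooth hypersurfaces.

Let $d$ be the distance to $\Sigma_t$ within $E_t$ in the metric $\hat g=f^{-2}g$. The horizon is at infinite $\hat g$-distance. By (W4), every nearest point on $\Sigma_t$ is regular. By (W5), the regular part is $W^{2,p}_{\rm loc}$ for all $p$. So its inward $\hat g$-normal exponential map $F(y,\tau)$ is $W^{1,p}_{\rm loc}$ with $p>n$. Such a map sends null sets to null sets and obeys the area formula [MM].

Let $\ell(y)=\sup\{\tau:d(F(y,\tau))=\tau\}$. Then $F$ maps $\{0<\tau<\ell(y)\}$ injectively onto almost all of $E_t$. At a.e. $y$ the normal is differentiable. There $dF$ is given by the usual Jacobi fields, and second variation excludes focal points before $\ell(y)$.

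Along such a geodesic, let $j$, $A_*$, $H_*$ be the area element, second fundamental form and mean curvature, with respect to $g$, determined by these Jacobi fields. The velocity is $-f\nu$, so the variation formulas and the static equation give
$$\partial_\tau j=-fH_*j,\qquad\partial_\tau(H_*/f)=|A_*|^2\ge H_*^2/(n-1).$$
Thus $H_*>0$ and $\partial_\tau(jf/H_*)\le-\frac n{n-1}f^2j$. The Jacobian of $F$ is $fj$. Writing $S_\tau=\{d=\tau\}$, we obtain for a.e. $\tau$
$$(n-1)\int_{\Sigma_t}\frac fH\ge n\int_{\{d<\tau\}}f+(n-1)\int_{S_\tau}\frac f{H_*}. \tag{8}$$
If $m=0$, take $\tau$ large and the proof is complete.

Let $m>0$. Along $\hat g$-geodesics $(s/f)\sin\alpha$ is constant, where $\alpha$ is the angle with the radial direction. Since $s/f\to\infty$ at the horizon, minimizing geodesics from $\Sigma_t$ arrive near the horizon almost radially inwards. Also, $d$ is locally semiconcave. So for large $\tau$, $S_\tau$ is a semiconcave radial graph over $S^{n-1}$, and $\langle X,\nu\rangle\to s_0$ uniformly on it as $\tau\to\infty$.

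The field $\nabla f$ is a positive multiple of $X$. So on a smooth closed hypersurface $S'$ we have $\operatorname{div}_{S'}(X/f)\le n-1$, and hence
$$\int_{S'}\frac Hf\langle X,\nu\rangle\le(n-1)|S'| .$$
Mollifications of $S_\tau$ have mean curvature bounded below, converging a.e. to the pointwise (Alexandrov) mean curvature. By Fatou's lemma, the inequality holds on $S_\tau$ with this mean curvature.

The pointwise mean curvature is at least $H_*$. Indeed, $d$ is bounded above by the distance to any smooth piece of hypersurface touching $\Sigma_t$ from outside at $y$, and such a piece can have second fundamental form arbitrarily close to $A(y)$. The Cauchy–Schwarz inequality now gives
$$(n-1)\int_{S_\tau}\frac f{H_*}\ge\frac1{|S_\tau|}\Big(\int_{S_\tau}\langle X,\nu\rangle^{1/2}\Big)^2\ge(s_0-o(1))\,\omega s_0^{n-1}.$$
Let $\tau\to\infty$ in (8). ∎

**Lemma 7.2.** *If the flow is smooth for times near $T>0$, then*
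$$e^{-aT}\mathcal I(T)\le\mathcal I_0+\frac2{n-1}\int_0^Te^{\frac{2t}{n-1}}\mathcal V(t)\,dt .$$

*Proof.* We use the elliptic regularizations of [HI1, §3] on $D=E_{T+2}\setminus\overline\Omega$. Along a sequence $\epsilon\to0$, these are smooth solutions of
$$\operatorname{div}\zeta=W,\qquad W=\sqrt{|\nabla u_\epsilon|^2+\epsilon^2},\qquad\zeta=\nabla u_\epsilon/W .$$
They converge to $u$ uniformly on $\overline D$, have uniformly bounded gradients, and satisfy $u_\epsilon\ge-\epsilon$. On $\Sigma$ they satisfy $u_\epsilon=0$ and $|\nabla u_\epsilon|\le H_++\epsilon$.

Put $\vartheta=\epsilon/W$. The level sets of $u_\epsilon-\epsilon z$ form a smooth IMCF in $M\times\mathbb R$, with normal $(\zeta,-\vartheta)$, mean curvature $W$, and $|A|^2=\operatorname{tr}((\nabla\zeta)^2)$.

**Step 1: a bound near the initial time.** Let $\psi>0$ be smooth on $M$ with $\psi>H_+$ on $\Sigma$. We claim that for small $\epsilon$,
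$$W\le\psi+C_\psi(u_\epsilon+\epsilon)\quad\text{on }\overline D. \tag{9}$$
This holds on $\partial D$ if $C_\psi$ is large. At a positive interior maximum of the difference, $W\ge\min_{\overline D}\psi$. At that point, along the flow in $M\times\mathbb R$, we have $\mathcal LW\le C$ by (4), $|\mathcal L\psi|\le C$, and $\mathcal Lu_\epsilon=1-2\vartheta^2\ge\frac12$. For large $C_\psi$ this contradicts the maximum principle.

**Step 2: an integral inequality.** Let $Y=f(W\zeta-\nabla_\zeta\zeta)+(\partial_\zeta f)\zeta-\nabla f$. The Ricci identity, the static equation and $|\zeta|^2=1-\vartheta^2$ give
$$\operatorname{div}Y=f(W^2-|A|^2)+2\langle\nabla f,\nabla u_\epsilon\rangle-n\vartheta^2f,$$
$$\langle Y,\nabla u_\epsilon\rangle=f|\nabla u_\epsilon|^2+\epsilon f\partial_\zeta\vartheta-\epsilon\vartheta\,\partial_\zeta f .$$
Let $\mathbf t$ be the tangential part of $\partial_z$, and $\gamma$ the induced metric of the level set. Then $|\mathbf t|^2=1-\vartheta^2$ and $WA(\mathbf t,\mathbf t)=-\epsilon\partial_\zeta\vartheta$. Expanding $|A-\frac W{n-1}(\gamma-\mathbf t\otimes\mathbf t)|^2\ge0$ gives
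$$|A|^2\ge\frac{W^2+2\epsilon\partial_\zeta\vartheta}{n-1}-\epsilon^2 .$$

Let $0\le\phi\in C_c^\infty(0,T+1)$, and integrate $\operatorname{div}(\phi(u_\epsilon)Y)$ over $D$. The terms containing $\epsilon\partial_\zeta\vartheta$ are $O(\epsilon)$ after an integration by parts, because $\vartheta$, $\operatorname{div}\zeta$ and $\nabla u_\epsilon$ are bounded. Taking $\phi(t)=e^{-at}\eta(t)$, we obtain
$$-\int_D e^{-au_\epsilon}\eta'(u_\epsilon)f|\nabla u_\epsilon|^2\le2\int_D\phi(u_\epsilon)\langle\nabla f,\nabla u_\epsilon\rangle+O(\epsilon).$$

**Step 3: limits.** Let $\eta$ increase from $0$ to $1$ on $[0,h]$, equal $1$ on $[h,T]$, and decrease to $0$ on $[T,T+h]$. Where $\eta'\le0$, use weak lower semicontinuity. Where $\eta'\ge0$, use (9) together with $W\rightharpoonup|\nabla u|$, which is (W2) in $M\times\mathbb R$. Letting $\epsilon\to0$ and applying the coarea formula gives
$$\int_T^{T+h}|\eta'|e^{-at}\int_{\Sigma_t}fH\,dt\le\int_0^h\eta'\int_{\Sigma_t}f(\psi+C_\psi h)\,dt+2\int\phi\int_{\Sigma_t}\partial_\nu f\,dt .$$

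As $t\downarrow0$, $E_t\to\Omega^+$ in $L^1$ and $P(E_t)\to P_0$, so the perimeter measures converge weakly. Letting $h\to0$ gives
$$e^{-aT}\int_{\Sigma_T}fH\le\int_{\partial^*\Omega^+}f\psi+2\int_0^Te^{-at}\big(V(E_t)+(n-2)m\omega\big)dt .$$
Finally let $\psi$ decrease to the upper semicontinuous function equal to $H_+$ on $\Sigma$ and to $0$ elsewhere. The first term on the right tends to a limit at most $\int_\Sigma fH_+$. Rearranging gives the lemma. ∎

**Proof of Theorem C.** Call $T>0$ *good* if the flow is smooth and star-shaped near time $T$. The end of $M_m$ is conformally compact, with $x=1/s$ and $\rho=(n-1)\log s$. By Theorem A, all large $T$ are good.

Brendle, Hung and Wang [BHW] proved that a smooth star-shaped $\Sigma_T$ with $H>0$ satisfies $\mathcal I(T)\ge(|\Sigma_T|/\omega)^a+V(E_T)/\omega$, with equality only for coordinate spheres. Equivalently, for good $T$,
$$\mathcal B(T):=e^{-aT}\mathcal I(T)-s_+^{n-2}-e^{\frac{2T}{n-1}}\mathcal V(T)\ge0 .$$
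Lemma 7.2 can be rewritten as
$$\mathcal I_0-s_+^{n-2}\ge\mathcal B(T)+\mathcal V(T)+\frac2{n-1}\int_0^Te^{\frac{2t}{n-1}}\big(\mathcal V(T)-\mathcal V(t)\big)dt. \tag{10}$$
By Lemma 7.1, it follows that $\mathcal I_0-s_+^{n-2}\ge\mathcal V(\infty)\ge V(\Omega^+)/\omega$.

Write $\Sigma_T=\{s=s_T(\theta)\}$ for large $T$. Then $V(E_T)=\int_{S^{n-1}}s_T^n$. Since $|\nu-Z|\to0$, we also have $e^TP_0=(1+o(1))\int_{S^{n-1}}s_T^{n-1}$. Hölder's inequality gives $\mathcal V(\infty)\ge s_+^n$. This proves (2).

Coordinate spheres give equality by direct computation. Conversely, suppose equality holds. Letting $T\to\infty$ in (10) shows that $\mathcal V\equiv\mathcal I_0-s_+^{n-2}$. Then (10) gives $\mathcal B(T)=0$ at every good time, so $\Sigma_T$ is a coordinate sphere at every good time.

Let $t_*\ge0$ be minimal such that all $T>t_*$ are good. Then $\{u\le t_*\}$ is a coordinate ball. Suppose $t_*>0$. Since $\mathcal V$ is continuous, $\{u=t_*\}$ has measure zero. By (W4), $\Sigma_t$ converges in $C^1$ to the boundary sphere of this ball as $t\uparrow t_*$. Near that sphere $\operatorname{div}Z>0$. So Proposition 5.3 applies with $t_0<t_*<t_1$ close to $t_*$, contradicting minimality.

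Hence $t_*=0$ and $\Omega^+$ is a coordinate ball. Its boundary has $H>0$, and $\Omega^+$ has least perimeter among bounded sets containing $\Omega$. So this boundary lies in $\Sigma$, since otherwise a small inward variation would decrease the perimeter. If $\Sigma$ is connected, it equals this sphere. ∎
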